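\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddc}{dd^c}
\newcommand{\Sing}{\operatorname{Sing}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[The converse to the Andreotti--Grauert theorem for nef line bundles]
{The converse to the Andreotti--Grauert theorem\\ for nef line bundles}
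\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nef line bundle on a complex projective manifold is $q$-ample if and only if it is $q$-positive. This answers the question of Demailly, Peternell and Schneider for nef line bundles, in every dimension and for every $q$. Both conditions are shown to be equivalent to a numerical one, through a Nakai--Moishezon criterion for the $q$-positivity of nef classes on compact K\"ahler manifolds. For $q=0$, this criterion is a theorem of Demailly and P\u{a}un. For arbitrary line bundles, where the converse to the Andreotti--Grauert theorem is known to fail, we prove it with a loss controlled by a dimensional constant.

As applications, we extend the Akizuki--Nakano vanishing theorem and the integral Lefschetz hyperplane theorem to nef $q$-ample line bundles.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

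\subsection{Partially positive line bundles}

Let $L$ be a line bundle on a complex projective manifold $X$ of dimension $n$, and let $0\leq q<n$. The cohomological and the metric descriptions of ampleness can each be weakened by allowing $q$ bad directions. One says that $L$ is \emph{$q$-ample} if for every coherent sheaf $\mathcal F$ on $X$ we have
\[
H^i(X,\mathcal F\otimes L^{\otimes m})=0\qquad\text{for all $i>q$ and $m\gg0$,}
\]
and that $L$ is \emph{$q$-positive} if it carries a smooth Hermitian metric whose curvature has at least $n-q$ positive eigenvalues at every point. Andreotti and Grauert~\cite{AG} proved that $q$-positive line bundles are $q$-ample. For $q=0$ the two notions agree, and Demailly, Peternell and Schneider~\cite{DPS96} asked whether they always do; see also~\cite{Totaro,Demailly-converse} and the survey~\cite{GK}.

The answer is positive on surfaces, by Matsumura~\cite[Theorem 1.3]{Matsumura}, and more generally for $q=n-1$, by Yang~\cite{Yang}. It is negative in general: Ottem~\cite[Theorem 10.3]{Ottem} gave counterexamples for $n/2-1<q<n-2$. For arbitrary $q$, the converse is known when $L$ is semi-ample~\cite[Theorem 1.4]{Matsumura}. In that case both conditions mean that the morphism defined by a multiple of $L$ has fibers of dimension at most $q$, which is Sommese's original notion of partial ampleness~\cite{Sommese}.

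\subsection{The nef case and main results}

A nef line bundle need not define a morphism, and it need not carry a smooth metric of semi-positive curvature~\cite[Example 1.7]{DPS94}. Thus the argument for semi-ample line bundles does not apply. Our main result settles the question for all nef line bundles, and provides a numerical substitute for the dimension of the fibers.

\begin{theorem}\label{thm: main}
Let $X$ be a complex projective manifold of dimension $n$, $H$ an ample divisor, and $L$ a nef line bundle on $X$. For $0\leq q<n$, the following are equivalent:
\begin{enumerate}
\item $L$ is $q$-positive;
\item $L$ is $q$-ample;
\item $L^{d-q}\cdot H^q\cdot V>0$ for every irreducible subvariety $V\subset X$ of dimension $d>q$.
\end{enumerate}
\end{theorem}

The equivalence of (1) and (3) holds for transcendental classes as well. We call a class in $H^{1,1}(X,\RR)$ \emph{$q$-positive} if it contains a smooth closed form with at least $n-q$ positive eigenvalues at every point.

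\begin{theorem}\label{thm: kahler}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $\alpha\in H^{1,1}(X,\RR)$ be a nef class. For $0\leq q<n$, the following are equivalent:
\begin{enumerate}
\item\label{k: positive} $\alpha$ is $q$-positive;
\item\label{k: numerical} $\int_V\alpha^{d-q}\wedge\omega^q>0$ for every irreducible analytic subset $V\subset X$ of dimension $d>q$;
\item\label{k: strong} for every $M>0$ there are $m>0$ and a smooth closed form $\theta\in m\alpha$ such that $\theta>-\omega$ and, at every point, at least $n-q$ eigenvalues of $\theta$ with respect to $\omega$ are greater than $M$.
\end{enumerate}
\end{theorem}

Equivalently, the least $q$ for which a nef class $\alpha$ is $q$-positive is
\[
\max_V\big(\dim V-\operatorname{nd}(\alpha|_V)\big),
\]
where $\operatorname{nd}$ is the numerical dimension. For $q=0$, Theorem~\ref{thm: kahler} is the characterization of K\"ahler classes among nef classes due to Demailly and P\u{a}un~\cite{DP}. Note that no uniformity in $V$ is required in~\eqref{k: numerical}. Condition~\eqref{k: strong} says that the negative eigenvalues can be made negligible in comparison with the $n-q$ largest ones, and it replaces semi-positivity in applications.

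Nefness cannot be dropped from Theorem~\ref{thm: main}, by Ottem's examples. However, the failure of the converse is bounded by the failure of nefness, with a constant that does not depend on $X$.

\begin{theorem}\label{thm: uniform}
Let $0\leq q<n$, and set $C=(q+1)\,2^{q+1}\binom{n}{q+1}$. Let $X$ be a complex projective manifold of dimension $n$, $L$ a line bundle, and $H$ an ample $\QQ$-divisor on $X$. If $L+H$ is nef and $L-CH$ is $q$-ample, then $L$ is $q$-positive.
\end{theorem}

We make no attempt to optimize $C$, and we do not obtain a characterization of $q$-positivity outside the nef cone.

\subsection{Vanishing and Lefschetz theorems}

Kodaira's vanishing theorem does not extend to $q$-ample line bundles, and the Lefschetz hyperplane theorem extends with rational but not with integral coefficients~\cite{Ottem}. For semi-ample line bundles both theorems are available~\cite{Girbau,Sommese}. We show that nefness is enough. By Theorem~\ref{thm: main}, the next two statements apply to every nef $q$-ample line bundle on a projective manifold.

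\begin{corollary}\label{cor: vanishing}
Let $L$ be a nef line bundle on a compact K\"ahler manifold $X$ of dimension $n$, and suppose that $c_1(L)$ satisfies Theorem~\ref{thm: kahler}\eqref{k: numerical}. Then,
\[
H^j(X,\Omega_X^i\otimes L)=0\qquad\text{for $i+j>n+q$.}
\]
\end{corollary}

\begin{corollary}\label{cor: lefschetz}
In the setting of Corollary~\ref{cor: vanishing}, let $D$ be the zero set of a non-zero section of $L$. Then, $X\setminus D$ is $(q+1)$-complete, and the pair $(X,D)$ is $(n-q-1)$-connected. In particular, $H^i(X,\ZZ)\rightarrow H^i(D,\ZZ)$ is bijective for $i<n-q-1$ and injective for $i=n-q-1$.
\end{corollary}

A sum of $q$-positive forms need not be $q$-positive, so $q$-positivity cannot be descended along a finite map by taking traces. For nef classes, the numerical criterion gives descent.

\begin{corollary}\label{cor: finite}
Let $f\colon X'\rightarrow X$ be a finite surjective morphism of compact K\"ahler manifolds, and $\alpha$ a nef class on $X$. Then, $\alpha$ is $q$-positive if and only if $f^*\alpha$ is $q$-positive.
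\end{corollary}

\subsection{The method and related work}

The basic difficulty is that $q$-positivity is not a convex condition on forms. We replace it by a convex one: a lower bound on the product of the $q+1$ smallest eigenvalues of a positive form. We construct forms satisfying such a bound in the classes $m\alpha+[\omega]$, working along analytic subsets of increasing dimension.

The induction on analytic subsets is that of Demailly and P\u{a}un~\cite{DP}. On each subset we first produce a current, by combining Lamari's duality argument~\cite{Lamari} with Yau's theorem, following Chiose~\cite{Chiose}, Xiao~\cite{Xiao} and Popovici~\cite{Popovici}. We then smooth the current and glue it to the form given by induction. Here we use the regularization of B{\l}ocki and Ko{\l}odziej~\cite{BK}, in the way introduced by Gao Chen~\cite{Chen} for the $J$-equation.

The closest earlier results are the numerical criteria for inverse Hessian equations, conjectured by Lejmi and Sz\'ekelyhidi~\cite{LS} and established in~\cite{Chen,DatarPingali,FangMa}. Our Corollary~\ref{cor: fixed class}, which is the analytic input for Theorem~\ref{thm: uniform}, is a weak form of these criteria, and we claim no novelty for it. Those criteria require one K\"ahler class to satisfy an inequality on all subvarieties at once. In Theorem~\ref{thm: kahler}, the class $m\alpha+[\omega]$ is only known to satisfy the inequality on $V$ for $m$ large depending on $V$. We deal with this in Proposition~\ref{prop: inductive step}, where the subset left to the next step of the induction is chosen independently of any nef class that is added later.

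Other criteria for $q$-ampleness in terms of subvarieties are due to Totaro~\cite{Totaro}, K\"uronya~\cite{Kuronya} and Brown~\cite{Brown}.

\subsection{Structure of the paper}

The results that we quote are stated in \S\ref{sec: preliminaries}, together with an estimate on convolutions. In \S\ref{sec: admissible} we introduce admissible classes and construct the currents mentioned above. The inductive step and the three theorems are proved in \S\ref{sec: proofs}, and the corollaries in \S\ref{sec: applications}.

\subsection{Conventions and Notation}

We fix $0\leq q<n$ and set $r:=q+1$. The manifold $X$ is connected, and analytic subsets are closed and reduced. We identify real $(1,1)$-forms with Hermitian forms, and list eigenvalues in increasing order $\lambda_1\leq\lambda_2\leq\cdots$. Thus, a form on $X$ has at least $n-q$ positive eigenvalues exactly when $\lambda_r>0$. We set $\ddc=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$, and normalize Lelong numbers so that $\log|z|$ has Lelong number $1$ at the origin.

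A class is \emph{nef} if for every $\epsilon>0$ it contains a smooth closed form $\geq-\epsilon\omega$. By the $\partial\bar\partial$-lemma, a line bundle on a compact K\"ahler manifold is $q$-positive if and only if its first Chern class is.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{K\"ahler geometry}

We will use the following theorem twice.

\begin{theorem}[Yau~\cite{Yau}]\label{thm: Yau}
Let $N$ be a connected compact K\"ahler manifold of dimension $d$, $\beta$ a K\"ahler class, and $\mu$ a smooth positive volume form with $\int_N\mu=\int_N\beta^d$. Then, there is a K\"ahler form $A\in\beta$ with $A^d=\mu$.
\end{theorem}

To work on singular subsets, we use resolutions in the following standard form.

\begin{lemma}\label{lem: resolution}
Let $B$ be a K\"ahler form on a compact manifold $X$, and $Z\subset X$ an analytic subset of pure dimension $d\geq1$. Let $\Sigma\subset Z$ be a nowhere dense analytic subset containing $\Sing Z$. Then, there are a resolution $\pi\colon N\rightarrow Z$ that is an isomorphism over $Z\setminus\Sigma$, a K\"ahler form $\kappa$ on $N$, and a smooth function $h$ on $N\setminus E$, where $E=\pi^{-1}(\Sigma)$, such that:
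\begin{enumerate}
\item $h$ tends to $-\infty$ along $E$;
\item $\kappa=\pi^*B+\ddc h$ on $N\setminus E$;
\item $[\pi^*B]-[\kappa]$ is the class of an effective $\RR$-divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hironaka's theorem, we can obtain $\pi$ from a sequence of blow-ups of the ambient manifold with smooth centers lying over $\Sigma$, in such a way that $E$ is a divisor. There is an effective divisor $E'$ with support $E$ such that $-E'$ is $\pi$-ample. For a suitable Hermitian metric on $\cO_N(E')$ with curvature $\Theta$, and for small $c>0$, the form $\kappa=\pi^*B-c\,\Theta$ is K\"ahler. Take $h=c\log|s|$, where $s$ is the canonical section of $\cO_N(E')$.
\end{proof}

\subsection{Plurisubharmonic functions}

We refer to~\cite[Chapters I and III]{Demailly-book} for this subsection. Let $T$ be a closed positive $(1,1)$-current and $\sigma>0$. By Siu's theorem~\cite{Siu}, the set $E_\sigma(T)$ of points where the Lelong number of $T$ is at least $\sigma$ is a nowhere dense analytic subset.

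For $e>0$, the \emph{regularized maximum} $\max_e(t_1,\ldots,t_k)$ is a smooth, symmetric, convex function, non-decreasing in each variable, which commutes with adding the same constant to all variables. It is the identity for $k=1$, and a variable $t_i$ can be omitted whenever $t_i+2e\leq t_j$ for some $j$; see~\cite[Lemma I.5.18]{Demailly-book}. In particular, if $w=\max_e(w_1,\ldots,w_k)$ for smooth functions $w_i$, and $\theta$ is a real $(1,1)$-form, then at each point
\begin{equation}\label{eq: regularized max}
\theta+\ddc w\geq\sum_i c_i\,(\theta+\ddc w_i)\qquad\text{for some $c_i\geq0$ with $\textstyle\sum_ic_i=1$.}
\end{equation}

\begin{construction}\label{con: convolution}
Let $N$ be a compact complex manifold of pure dimension $d\geq1$, $\theta$ a smooth closed real $(1,1)$-form, and $T=\theta+\ddc u$ a positive current. Choose finitely many charts $z_i$, $i\geq1$, onto the ball of radius $4$ in $\CC^d$, such that the sets $\{|z_i|<1\}$ cover $N$. Set $N_i=\{|z_i|<2\}$. On the $i$-th chart write $\theta=\ddc p_i$, so that $u_i=u+p_i$ is plurisubharmonic. Subtracting a constant from $p_i$, we assume that $u_i\leq0$ on $\{|z_i|\leq3\}$.

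Fix a smooth radial probability density $\chi$ supported in the unit ball, and let $\chi_\rho(z)=\rho^{-2d}\chi(z/\rho)$. For $0<\rho\leq1$ we set
\[
v_{i,\rho}=u_i*\chi_\rho-p_i\qquad\text{on $\overline{N_i}$,}
\]
where the convolution is taken in the $i$-th chart. Then, $\theta+\ddc v_{i,\rho}=T*\chi_\rho$.
\end{construction}

The next lemma compares the convolutions in different charts. It is a version of estimates in~\cite{BK,Chen}, and we include a proof.

\begin{lemma}\label{lem: convolution}
There is a constant $C_1>0$, depending only on the charts and on $\chi$, with the following property. Let $\sigma>0$, and let $K\subset N\setminus E_\sigma(T)$ be compact. Then, for all sufficiently small $\rho$ and all $i,j$:
\begin{enumerate}
\item\label{conv: lower} $v_{i,\rho}\geq2\sigma\log\rho$ on $K\cap\overline{N_i}$;
\item\label{conv: compare} if $x\in\overline{N_i}\cap\overline{N_j}$ and $v_{i,\rho}(x)\geq4\sigma\log\rho$, then $v_{j,\rho}(x)\geq v_{i,\rho}(x)-C_1\sigma$.
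\end{enumerate}
\end{lemma}

\begin{proof}
The function $u_i*\chi_\rho(x)$ is convex in $\log\rho$. As $\rho$ decreases to $0$, the continuous functions
\[
x\longmapsto\frac{u_i*\chi_1(x)-u_i*\chi_\rho(x)}{\log(1/\rho)}
\]
decrease to the Lelong number of $T$ at $x$. By compactness, they are less than $\sigma$ on $K\cap\overline{N_i}$ for small $\rho$. Since $u_i*\chi_1$ and $p_i$ are bounded on $\overline{N_i}$, this gives~\eqref{conv: lower}.

For~\eqref{conv: compare}, we work in the $i$-th chart, and write $\mathbb B(x,s)$ for the closed ball of radius $s$. Convolution at $x$ in the $j$-th chart is integration against a probability measure $\mu$. There is $R\geq2$, depending only on the charts and on $\chi$, such that for small $\rho$ the measure $\mu$ is supported in $\mathbb B(x,R\rho)$ and has density at most $R\rho^{-2d}$.

Let $\ell(s)$ be the maximum of $u_i$ on $\mathbb B(x,s)$. This function is convex in $\log s$, and
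\[
\ell(1)\leq0,\qquad \ell(\rho)\geq u_i*\chi_\rho(x)\geq5\sigma\log\rho
\]
for small $\rho$. Therefore,
\[
\Delta:=\ell(2R\rho)-\ell(\rho)\leq\log(2R)\,\frac{\ell(1)-\ell(\rho)}{\log(1/\rho)}\leq5\sigma\log(2R).
\]
The function $g=\ell(2R\rho)-u_i$ is superharmonic and non-negative on $\mathbb B(x,2R\rho)$, and $g(y)=\Delta$ for some $y\in\mathbb B(x,\rho)$. We have
\[
\mathbb B(x,R\rho)\subset\mathbb B(y,(R+1)\rho)\subset\mathbb B(x,2R\rho),
\]
so the mean value inequality at $y$ gives $\int g\,d\mu\leq C_0\Delta$, with $C_0$ depending only on $R$ and $d$. Hence $\int u_i\,d\mu\geq u_i*\chi_\rho(x)-C_0\Delta$. Finally, $u_j-u_i=p_j-p_i$ is smooth, so
\[
v_{j,\rho}(x)=\int u_i\,d\mu-p_i(x)+O(\rho)\geq v_{i,\rho}(x)-C_0\Delta-O(\rho),
\]
uniformly in $x$. We can take $C_1=5C_0\log(2R)+1$.
\end{proof}

\subsection{Partially ample divisors}

A $\QQ$-divisor is $q$-ample if some positive integral multiple is. It is immediate from the definition that $q$-ampleness is preserved by restriction to subvarieties. We need two further results.

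\begin{theorem}[{Totaro~\cite[Theorems 8.3 and 9.1]{Totaro}}]\label{thm: Totaro}
Let $Z$ be an irreducible complex projective variety of dimension $d$, and let $D$ be a $\QQ$-Cartier $\QQ$-divisor on $Z$.
\begin{enumerate}
\item\label{totaro: open} If $D$ is $q$-ample and $H$ is ample, then $D-\epsilon H$ is $q$-ample for all small rational $\epsilon>0$.
\item\label{totaro: top} $D$ is $(d-1)$-ample if and only if $-D$ is not pseudo-effective.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Siu, see~\cite[Theorem 2.2.15]{Lazarsfeld}}]\label{thm: Siu bigness}
Let $P$ and $Q$ be nef $\QQ$-divisors on an irreducible projective variety of dimension $d$. If $P^d>d\,P^{d-1}\cdot Q$, then $P-Q$ is big.
\end{theorem}

\section{Admissible classes}\label{sec: admissible}

In this section we introduce the convex condition that replaces $q$-positivity. We then show that an inequality between two intersection numbers produces a current satisfying it.

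\subsection{Definition and first properties}

Let $W$ be a complex vector space with a positive definite Hermitian form $\omega$, and let $A\geq0$ be a Hermitian form on $W$. We set
\[
F_\omega(A)=\inf_{P}\big(\det\nolimits_{\omega}(A|_P)\big)^{1/r},
\]
where $P$ runs over the $r$-dimensional subspaces of $W$. In particular, $F_\omega(A)=+\infty$ if $\dim W<r$, and $F_\omega$ does not decrease under restriction to a subspace.

\begin{lemma}\label{lem: linear algebra}
Suppose that $\dim W\geq r$.
\begin{enumerate}
\item\label{la: formula} We have $F_\omega(A)=(\lambda_1\cdots\lambda_r)^{1/r}\leq\lambda_r$, where the $\lambda_i$ are the eigenvalues of $A$ with respect to $\omega$. In particular, $F_\omega(A)$ is continuous in $A$ and $\omega$.
\item\label{la: concave} The function $F_\omega$ is homogeneous of degree $1$, and $F_\omega(A+A')\geq F_\omega(A)+F_\omega(A')$. Thus, it is concave and non-decreasing.
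\item\label{la: metric} If $\omega\leq t\omega'$, then $F_\omega(A)\geq t^{-1}F_{\omega'}(A)$.
\item\label{la: limit} Let $Q\geq0$ be a Hermitian form with kernel $W_0$. Let $A$ be any Hermitian form on $W$ such that $A|_{W_0}>0$ and $F_\omega(A|_{W_0})>a$. Then, $A+tQ>0$ and $F_\omega(A+tQ)>a$ for all $t\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point~\eqref{la: formula} follows from the min-max principle, and~\eqref{la: concave} from Minkowski's determinant inequality on each $P$. Point~\eqref{la: metric} is clear from the definition. For~\eqref{la: limit}, note that as $t\rightarrow\infty$ the lowest $\dim W_0$ eigenvalues of $A+tQ$ converge to those of $A|_{W_0}$, while the others tend to $+\infty$. We conclude by~\eqref{la: formula}.
\end{proof}

\begin{definition}\label{def: admissible}
Let $a>0$. A Hermitian form $A$ on $(W,\omega)$ is \emph{$a$-admissible} if $A>0$ and $F_\omega(A)>a$.

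Let $(X,\omega)$ be a compact K\"ahler manifold and $Z\subset X$ an analytic subset. A class in $H^{1,1}(X,\RR)$ is \emph{$a$-admissible along $Z$} if it contains a smooth closed form that is $a$-admissible on $T_xX$ for every $x\in Z$.
\end{definition}

\begin{remark}\label{rmk: admissible}
By Lemma~\ref{lem: linear algebra}, the $a$-admissible forms make up an open convex set, stable under adding semi-positive forms. Hence a form as in Definition~\ref{def: admissible} is $a$-admissible on a neighborhood of $Z$. Since $Z$ is compact, it also follows that a class which is $a$-admissible along $Z$ remains so after adding a nef class. Every class is $a$-admissible along the empty set.
\end{remark}

\subsection{Currents from intersection numbers}

For $r=1$, the following proposition is a result of Popovici~\cite{Popovici}.

\begin{proposition}\label{prop: current}
Let $N$ be a connected compact complex manifold of dimension $d\geq r$, with K\"ahler forms $\theta$ and $\omega$. Let $a>0$, and suppose that
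\[
\int_N\theta^d\geq\binom dr a^r\int_N\theta^{d-r}\wedge\omega^r.
\]
Then, there is a positive current $T=\theta+\ddc u$ with the following property. If $\omega_0$ is a K\"ahler form with constant coefficients on a coordinate ball, and $\omega_0\leq\omega$ there, then
\[
F_{\omega_0}(T*\chi_\rho)\geq a
\]
wherever the convolution is defined.
\end{proposition}

\begin{proof}
For a semi-positive $(d-1,d-1)$-form $\Omega$ at a point of $N$, define a non-negative form of top degree by
\[
\Phi_\omega(\Omega)=\inf\{A\wedge\Omega: A\geq0,\ F_\omega(A)\geq1\}.
\]
The function $\Phi_\omega$ is concave, non-decreasing, and homogeneous of degree $1$. On positive definite forms it is continuous, by concavity, and positive, because $F_\omega(A)\geq1$ forces $\lambda_d\geq1$. By definition,
\begin{equation}\label{eq: duality}
A\wedge\Omega\geq F_\omega(A)\,\Phi_\omega(\Omega)\qquad\text{for all $A\geq0$.}
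\end{equation}

\emph{Step 1.} We claim that every smooth positive definite $(d-1,d-1)$-form $\Omega$ with $\ddc\Omega=0$ satisfies
\begin{equation}\label{eq: gauduchon}
\int_N\theta\wedge\Omega\geq a\int_N\Phi_\omega(\Omega).
\end{equation}
Let $g>0$ be a smooth function with $g\,\omega^d\leq\Phi_\omega(\Omega)$. By Theorem~\ref{thm: Yau}, there is a K\"ahler form $A\in[\theta]$ with $A^d=cg\,\omega^d$, where $c=\int\theta^d/\int g\,\omega^d$. Define positive functions $f_1$ and $f_2$ by
\[
A\wedge\Omega=f_1\,\omega^d,\qquad\binom dr A^{d-r}\wedge\omega^r=f_2\,\omega^d.
\]
Then, $f_2$ is the $(d-r)$-th elementary symmetric function of the eigenvalues of $A$. Hence $f_2\geq\lambda_{r+1}\cdots\lambda_d$, and $F_\omega(A)^rf_2\geq cg$. By~\eqref{eq: duality} we have $f_1\geq F_\omega(A)g$, so that $f_1^rf_2\geq cg^{r+1}$. H\"older's inequality now gives
\[
\Big(\int f_1\,\omega^d\Big)^r\int f_2\,\omega^d\geq\Big(\int(f_1^rf_2)^{\frac1{r+1}}\,\omega^d\Big)^{r+1}\geq c\,\Big(\int g\,\omega^d\Big)^{r+1}=\Big(\int g\,\omega^d\Big)^r\int\theta^d.
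\]
Since $\ddc\Omega=0$, we have $\int f_1\,\omega^d=\int\theta\wedge\Omega$. Moreover, $\int f_2\,\omega^d=\binom dr\int\theta^{d-r}\wedge\omega^r$. The hypothesis therefore yields $\int\theta\wedge\Omega\geq a\int g\,\omega^d$. Letting $g\,\omega^d$ converge uniformly to $\Phi_\omega(\Omega)$, we obtain~\eqref{eq: gauduchon}.

\emph{Step 2.} Let $\mathcal E$ be the Fr\'echet space of smooth real $(d-1,d-1)$-forms. In $\mathcal E\times\RR$, consider
\begin{align*}
\mathcal U&=\Big\{(\Omega,t):\Omega\text{ is positive definite and }t<a\int\Phi_\omega(\Omega)\Big\},\\
\mathcal V&=\Big\{\Big(\Omega,\int\theta\wedge\Omega\Big):\ddc\Omega=0\Big\}.
\end{align*}
The set $\mathcal U$ is open and convex, and by Step 1 it does not meet the linear subspace $\mathcal V$. By the Hahn--Banach theorem, there are a real $(1,1)$-current $T$ and $b\in\RR$ such that $(\Omega,t)\mapsto\langle T,\Omega\rangle-bt$ is positive on $\mathcal U$ and zero on $\mathcal V$. Letting $t\rightarrow-\infty$ shows that $b\geq0$. If $b$ were zero, $\langle T,\omega^{d-1}\rangle$ would be both positive and zero. Hence we may assume $b=1$, and then
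\begin{equation}\label{eq: T}
\langle T,\Omega\rangle\geq a\int\Phi_\omega(\Omega)\qquad\text{for all positive definite $\Omega\in\mathcal E$.}
\end{equation}
In particular, $T$ is positive. The current $T-\theta$ annihilates all $\ddc$-closed $(d-1,d-1)$-forms, and these include the $(d-1,d-1)$-components of all closed $(2d-2)$-forms. Thus $T-\theta$ is exact, and $T=\theta+\ddc u$ by the $\partial\bar\partial$-lemma.

\emph{Step 3.} Let $\omega_0\leq\omega$ be as in the statement. By Lemma~\ref{lem: linear algebra}\eqref{la: metric} we have $F_\omega\leq F_{\omega_0}$, hence $\Phi_\omega\geq\Phi_{\omega_0}$. Fix a point $x$ where the convolution is defined, and set $A=T*\chi_\rho(x)$. Let $\Omega_0$ be a positive definite $(d-1,d-1)$-form with constant coefficients. Applying~\eqref{eq: T} to $\chi_\rho(x-\cdot)\,\Omega_0+t\omega^{d-1}$ and letting $t$ decrease to $0$, we get
\[
A\wedge\Omega_0\geq a\,\Phi_{\omega_0}(\Omega_0).
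\]
As $\Phi_{\omega_0}$ is non-decreasing, the same inequality follows for semi-positive $\Omega_0$.

The set $\{A'\geq0:F_{\omega_0}(A')\geq a\}$ is closed, convex, and stable under adding semi-positive forms. Hence every linear functional that is bounded below on it is given by a semi-positive $\Omega_0$, and its infimum is $a\,\Phi_{\omega_0}(\Omega_0)$. So $A$ cannot be separated from this set, and therefore belongs to it.
\end{proof}

\section{Construction of partially positive forms}\label{sec: proofs}

In this section $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$. We first prove the inductive step, then Theorem~\ref{thm: kahler}, and finally Theorems~\ref{thm: uniform} and~\ref{thm: main}.

\subsection{The inductive step}

Given a K\"ahler class $\beta$, a number $a>0$, and an irreducible analytic subset $V\subset X$ of dimension $d\geq r$, we consider the inequality
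\begin{equation}\label{eq: numerical}
\int_V\beta^d>\binom dr a^r\int_V\beta^{d-r}\wedge\omega^r.
\end{equation}
It is essential that the subset $Y$ in the next statement does not depend on $\gamma$.

\begin{proposition}\label{prop: inductive step}
Let $\beta$ be a K\"ahler class on $X$, let $a>0$, and let $Z\subset X$ be an analytic subset of dimension $d\geq0$. If $d\geq r$, assume that~\eqref{eq: numerical} holds for every $d$-dimensional irreducible component $V$ of $Z$.

Then, there is an analytic subset $Y\subset Z$ with $\dim Y<d$ such that, for every nef class $\gamma$, if $\beta+\gamma$ is $a$-admissible along $Y$, then it is $a$-admissible along $Z$.
\end{proposition}

\begin{proof}
If $d=0$ we take $Y=\emptyset$, since the value of a form at finitely many points can be prescribed within its class. Assume that $d\geq1$. Let $Z_d$ be the union of the $d$-dimensional components of $Z$, and $Z'$ the union of the other components. Fix a K\"ahler form $B\in\beta$. We apply Lemma~\ref{lem: resolution} to $Z_d$ and $\Sigma=Z_d\cap\Sing Z$, obtaining $\pi\colon N\rightarrow Z_d$, $E$, $\kappa$ and $h$.

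\emph{Step 1: the choice of $Y$.} For small $\tau>0$, consider the K\"ahler forms
\[
\theta_\tau=(1-3\tau)\pi^*B+\tau\kappa,\qquad\omega_\tau=\pi^*\omega+\tau\kappa
\]
on $N$. Note that
\begin{equation}\label{eq: budget}
\pi^*B+2\tau\,\ddc h=\theta_\tau+\tau\pi^*B+\tau\kappa\qquad\text{on $N\setminus E$.}
\end{equation}
Suppose that $d\geq r$. Since~\eqref{eq: numerical} is strict, we can fix $\tau$ so small that Proposition~\ref{prop: current} applies to $\theta_\tau$, $\omega_\tau$ and the constant $(1+\tau)a$ on every connected component of $N$. Let $T=\theta_\tau+\ddc u$ be the resulting current. If $d<r$, we fix any small $\tau$ and take $T=\theta_\tau$.

We perform Construction~\ref{con: convolution} for $T$. We take the charts so small that on each of them $\omega_0\leq\omega_\tau\leq(1+\tau)\omega_0$ for some form $\omega_0$ with constant coefficients. By Lemma~\ref{lem: linear algebra}\eqref{la: metric}, for all $i$ and $\rho$ we have
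\begin{equation}\label{eq: local forms}
\theta_\tau+\ddc v_{i,\rho}\geq0\qquad\text{and}\qquad F_{\omega_\tau}(\theta_\tau+\ddc v_{i,\rho})\geq a.
\end{equation}
Fix $\eta>0$ such that $\eta\,\ddc|z_i|^2\leq\frac\tau2\kappa$ on $\overline{N_i}$ for all $i$. Set $\sigma=\eta/C_1$, where $C_1$ is the constant of Lemma~\ref{lem: convolution}, and define
\[
Y=Z'\cup\Sigma\cup\pi(E_\sigma(T)).
\]
By Siu's theorem and the proper mapping theorem, this is an analytic subset of dimension less than $d$.

\emph{Step 2: local potentials.} Let $\gamma$ be a nef class such that $\beta+\gamma$ is $a$-admissible along $Y$. Choose a smooth closed form $G\in\gamma$ with $G\geq-\tau B$, and set $\Theta=B+G$. There are a smooth function $\psi$ on $X$ and an open neighborhood $U\subset X$ of $Y$ such that $\Theta+\ddc\psi$ is $a$-admissible on $U$. Let $U'\Subset U$ be a smaller open neighborhood of $Y$, and set $N_0=\pi^{-1}(U)$ and $K=N\setminus\pi^{-1}(U')$. The compact set $K$ meets neither $E$ nor $E_\sigma(T)$. Define
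\begin{align*}
w_0&=\pi^*\psi+3\sigma\log\rho&&\text{on $\overline{N_0}\setminus E$,}\\
w_i&=v_{i,\rho}-\eta|z_i|^2+2\tau h&&\text{on $\overline{N_i}\setminus E$, for $i\geq1$.}
\end{align*}
On $N\setminus E$ the map $\pi$ is an embedding, and we measure admissibility there with respect to $\pi^*\omega$.

Each form $\pi^*\Theta+\ddc w_i$ is $a$-admissible on $N_i\setminus E$. For $i=0$, this holds because admissibility is preserved by restriction to subspaces. For $i\geq1$, the choices of $G$ and $\eta$ together with~\eqref{eq: budget} give
\[
\pi^*\Theta+\ddc w_i\geq(\theta_\tau+\ddc v_{i,\rho})+\tfrac\tau2\kappa,
\]
and we conclude by~\eqref{eq: local forms} and Lemma~\ref{lem: linear algebra}, as $\pi^*\omega\leq\omega_\tau$.

\emph{Step 3: gluing.} We claim that the following holds for $\rho$ small enough. If $i\geq0$ and $x\in\partial N_i\setminus E$, then there is $j\geq0$ with $x\in N_j$ and
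\begin{equation}\label{eq: domination}
w_j(x)\geq w_i(x)+2\eta.
\end{equation}
There are three cases. In each of them, $O(1)$ denotes a quantity bounded independently of $x$ and $\rho$.

If $i=0$, then $x\in K$. Choose $j\geq1$ with $x\in N_j$. Since $h$ is bounded on $K$, Lemma~\ref{lem: convolution}\eqref{conv: lower} gives $w_j(x)\geq2\sigma\log\rho-O(1)$. On the other hand, $w_0(x)=3\sigma\log\rho+O(1)$, so~\eqref{eq: domination} holds for small $\rho$.

Suppose that $i\geq1$ and $v_{i,\rho}(x)\geq4\sigma\log\rho$. Choose $j\geq1$ with $|z_j(x)|<1$. Since $|z_i(x)|=2$, Lemma~\ref{lem: convolution}\eqref{conv: compare} gives $w_j(x)-w_i(x)\geq-C_1\sigma+3\eta=2\eta$.

Finally, suppose that $i\geq1$ and $v_{i,\rho}(x)<4\sigma\log\rho$. By Lemma~\ref{lem: convolution}\eqref{conv: lower} we have $x\notin K$, so $x\in N_0$. As $h$ is bounded above, $w_i(x)\leq4\sigma\log\rho+O(1)$. Thus~\eqref{eq: domination} holds with $j=0$ for small $\rho$. This proves the claim.

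Fix such a $\rho$. For $x\in N\setminus E$, set
\[
w(x)=\max\nolimits_{\eta/2}\big(w_i(x): i\geq0,\ x\in N_i\big).
\]
By~\eqref{eq: domination}, the function $w_i$ can be omitted near every point of $\partial N_i\setminus E$, so $w$ is smooth. By~\eqref{eq: regularized max} and Remark~\ref{rmk: admissible}, the form $\pi^*\Theta+\ddc w$ is $a$-admissible on $N\setminus E$. Moreover, $w=w_0$ near $E$, because $E\subset N_0$ and $h$ tends to $-\infty$ along $E$.

\emph{Step 4: extension to $X$.} Set $S=Z'\cup\Sigma$, so that $S\subset Y$. Then, $Z\setminus S\simeq N\setminus E$ is a closed submanifold of $X\setminus S$, and $w-\psi-3\sigma\log\rho$ is a smooth function with compact support on it. Extend this function to a smooth function $f$ on $X$ that vanishes on an open neighborhood $U''\subset U$ of $S$. The form
\[
A=\Theta+\ddc(\psi+f)\in\beta+\gamma
\]
is $a$-admissible on $U''$. At every point $x$ of the compact set $Z\setminus U''$, its restriction to $T_xZ$ is $a$-admissible by Step 3.

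Cover $Z\setminus U''$ by finitely many charts of $X\setminus S$ in which $Z$ is a coordinate subspace. Multiply the squared norm of the normal coordinates in each chart by a suitable non-negative cut-off function, and let $\varrho$ be the sum. Then, $\ddc\varrho\geq0$ at all points of $Z$, and the kernel of $\ddc\varrho$ at $x\in Z\setminus U''$ is $T_xZ$. By Lemma~\ref{lem: linear algebra}\eqref{la: limit}, at each point of $Z$ the form $A+t\,\ddc\varrho$ is $a$-admissible for $t\gg0$. The set of points of $Z$ where this holds is open and increases with $t$. By compactness, a single $t$ works on all of $Z$.
\end{proof}

Taking $\gamma=0$ and arguing by induction on $\dim Z$, we get the following statement; compare~\cite{Chen,DatarPingali,FangMa}.

\begin{corollary}\label{cor: fixed class}
Let $\beta$ be a K\"ahler class and $a>0$. If~\eqref{eq: numerical} holds for every irreducible analytic subset $V\subset X$ of dimension at least $r$, then $\beta$ contains a K\"ahler form $A$ with $F_\omega(A)>a$ everywhere.
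\end{corollary}

\subsection{Proof of Theorem~\ref{thm: kahler}}

Clearly~\eqref{k: strong} implies~\eqref{k: positive}. We prove the other two implications separately.

\begin{proof}[Proof that~\eqref{k: numerical} implies~\eqref{k: strong}]
Set $a=M+1$ and $\beta_m=m\alpha+[\omega]$, which is a K\"ahler class for all $m\geq0$. We show by induction on $d=\dim Z$ that, for every analytic subset $Z\subset X$, the class $\beta_m$ is $a$-admissible along $Z$ for all $m\gg0$. There is nothing to prove for the empty set.

Suppose that $d\geq r$, and let $V$ be a $d$-dimensional component of $Z$. All the numbers $\int_V\alpha^j\wedge\omega^{d-j}$ are non-negative, so
\[
\int_V\beta_m^d\geq m^{d-q}\int_V\alpha^{d-q}\wedge\omega^q,\qquad\text{while}\qquad\int_V\beta_m^{d-r}\wedge\omega^r=O(m^{d-q-1}).
\]
By~\eqref{k: numerical}, there is $m_0$ such that $\beta_{m_0}$ satisfies~\eqref{eq: numerical} on each of the finitely many $d$-dimensional components of $Z$. If $d<r$, take $m_0=0$.

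Let $Y$ be the subset given by Proposition~\ref{prop: inductive step} for $\beta_{m_0}$. By induction, $\beta_m$ is $a$-admissible along $Y$ for all large $m\geq m_0$. Applying the proposition with $\gamma=(m-m_0)\alpha$, we find that $\beta_m$ is $a$-admissible along $Z$. This completes the induction.

For $Z=X$, we obtain $m>0$ and a K\"ahler form $A\in\beta_m$ with $\lambda_r(A)\geq F_\omega(A)>M+1$ everywhere. The form $\theta=A-\omega$ satisfies~\eqref{k: strong}.
\end{proof}

\begin{proof}[Proof that~\eqref{k: positive} implies~\eqref{k: numerical}]
Let $\theta\in\alpha$ be a smooth closed form with $\lambda_r(\theta)>0$ everywhere. By compactness, $\lambda_r(\theta)\geq2b$ for some $b>0$. Suppose that $\int_V\alpha^{d-q}\wedge\omega^q=0$ for an irreducible $V$ of dimension $d>q$. We apply Lemma~\ref{lem: resolution} to $V$, $\Sigma=\Sing V$ and $B=\omega$, obtaining $\pi\colon N\rightarrow V$, $E$, $\kappa$ and $h$.

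First, we claim that
\begin{equation}\label{eq: zero numbers}
\int_N(\pi^*\alpha)^j\wedge\kappa^{d-j}=0\qquad\text{for $d-q\leq j\leq d$.}
\end{equation}
These numbers are non-negative. Since $[\pi^*\omega]-[\kappa]$ is effective and all the other classes involved are nef, they do not decrease when the factors $\kappa$ are replaced, one at a time, by $\pi^*\omega$. Next, $t[\omega]-\alpha$ is K\"ahler for some $t>0$. Hence $\int_V\alpha^j\wedge\omega^{d-j}\leq t^{j-d+q}\int_V\alpha^{d-q}\wedge\omega^q=0$, proving~\eqref{eq: zero numbers}.

On $N\setminus E$, consider the form
\[
\theta'=\pi^*\theta+2b\,\ddc h=\pi^*(\theta-2b\omega)+2b\kappa.
\]
At each point of $N\setminus E$ we have $\theta'\geq2b\kappa$ on a subspace of codimension at most $q$ of the tangent space. Moreover, $\theta'-b\kappa\geq-C_2\kappa$ on $N\setminus E$ for some constant $C_2>0$.

Let $\epsilon>0$. Since $\pi^*\alpha$ is nef, there is a K\"ahler form $A=\pi^*\theta+\epsilon\kappa+\ddc\varphi$ on $N$. Set
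\[
\mu=\sum_{j=d-q}^{d}A^j\wedge\kappa^{d-j},\qquad c=\frac{b^d\int_N\kappa^d}{\int_N\mu}.
\]
By~\eqref{eq: zero numbers}, we have $c\rightarrow\infty$ as $\epsilon\rightarrow0$. By Theorem~\ref{thm: Yau}, there is a K\"ahler form $A'=b\kappa+\ddc\varphi'$ with $(A')^d=c\mu$.

The function $\varphi-\varphi'-2bh$ tends to $+\infty$ along $E$, so it attains its minimum at a point $x\in N\setminus E$. At this point,
\[
A\geq(\theta'-b\kappa)+A'.
\]
Let $\lambda_1\leq\cdots\leq\lambda_d$ be the eigenvalues of $A$ with respect to $\kappa$ at $x$. The last inequality has two consequences. It gives $A\geq b\kappa$ on a subspace of codimension at most $q$, so that $\lambda_i\geq b$ for $i>q$. It also gives $A'\leq A+C_2\kappa$. Therefore, at $x$,
\[
c\,\frac{\mu}{\kappa^d}=\frac{(A')^d}{\kappa^d}\leq\prod_{i=1}^d(\lambda_i+C_2)\leq\Big(1+\frac{C_2}{b}\Big)^{d-q}\lambda_{q+1}\cdots\lambda_d\prod_{i=1}^q(\lambda_i+C_2).
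\]
The right-hand side is a linear combination of square-free monomials of degree at least $d-q$ in the positive numbers $\lambda_i$. Hence it is at most $C_3\,\mu/\kappa^d$, where $C_3$ depends only on $b$, $C_2$ and $d$. We obtain $c\leq C_3$ for every $\epsilon>0$, a contradiction.
\end{proof}

\begin{example}\label{exm: sharpness}
We show that two features of Theorem~\ref{thm: kahler} are necessary.
\begin{enumerate}
\item Condition~\eqref{k: numerical} has to be imposed on proper subvarieties too. Let $X$ be the blow-up of $\PP^n$ at a point, with $n\geq2$, and let $\alpha$ be the pullback of the hyperplane class. Then, $\alpha^n>0$, but $\alpha$ is zero on the exceptional divisor, so it is not $(n-2)$-positive.
\item In~\eqref{k: strong} we cannot ask for $\theta\geq0$. Let $X$ be the ruled surface associated with the non-split extension of the trivial line bundle by itself on an elliptic curve. The class of $\cO_X(1)$ is nef and non-zero, so it satisfies~\eqref{k: numerical} with $q=1$. By~\cite[Example 1.7]{DPS94}, it contains no smooth semi-positive form.
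\end{enumerate}
\end{example}

\subsection{Proofs of Theorems~\ref{thm: uniform} and~\ref{thm: main}}

It remains to turn $q$-ampleness into the inequalities~\eqref{eq: numerical}.

\begin{proof}[Proof of Theorem~\ref{thm: uniform}]
The $\QQ$-divisor $D=L+2H$ is ample. Let $V\subset X$ be an irreducible subvariety of dimension $d\geq r$, and set $s_i=D^{d-i}\cdot H^i\cdot V>0$. Since $D-H$ is nef, we have $s_0\geq s_1\geq\cdots\geq s_d$.

Let $Z$ be the intersection of $V$ with $d-r$ general members of a very ample multiple of $D$. By Bertini's theorem, $Z$ is irreducible of dimension $r=q+1$. The restriction of $L-CH$ to $Z$ is $q$-ample. By Theorem~\ref{thm: Totaro}\eqref{totaro: top}, the divisor
\[
CH-L=(C+2)H-D
\]
is not big on $Z$. Theorem~\ref{thm: Siu bigness} then gives $(C+2)\,H^r\cdot Z\leq r\,H^{r-1}\cdot D\cdot Z$, that is, $(C+2)s_r\leq rs_{r-1}$. Hence
\[
s_0\geq s_{r-1}\geq\frac{C+2}{r}\,s_r>2^r\binom nr s_r\geq2^r\binom dr s_r.
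\]
Let $\omega\in c_1(H)$ be a K\"ahler form. We have shown that~\eqref{eq: numerical} holds on every $V$, with $\beta=c_1(D)$ and $a=2$. By Corollary~\ref{cor: fixed class}, there is a K\"ahler form $A\in c_1(D)$ with $\lambda_r(A)>2$ everywhere. Then, $A-2\omega\in c_1(L)$ has at least $n-q$ positive eigenvalues at every point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Conditions (1) and (3) are equivalent by Theorem~\ref{thm: kahler}, and (1) implies (2) by the theorem of Andreotti and Grauert~\cite{AG}. Suppose that $L$ is $q$-ample. By Theorem~\ref{thm: Totaro}\eqref{totaro: open}, $L-C\epsilon H$ is $q$-ample for some rational $\epsilon>0$. Since $L+\epsilon H$ is nef, Theorem~\ref{thm: uniform} applied to $\epsilon H$ shows that $L$ is $q$-positive.
\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Akizuki--Nakano vanishing}

We follow the proof of Girbau's theorem for semi-positive line bundles~\cite{Girbau}; see also~\cite[\S VII.4]{Demailly-book}. Theorem~\ref{thm: kahler}\eqref{k: strong} takes the place of semi-positivity.

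\begin{proof}[Proof of Corollary~\ref{cor: vanishing}]
Fix $t>n+1$. By Theorem~\ref{thm: kahler}, there are $m>0$ and a smooth closed form $\theta\in m\,c_1(L)$ whose eigenvalues satisfy $\lambda_1>-1$ and $\lambda_{q+1}>t^2$ everywhere. Give $L$ a metric with curvature form $\theta/m$, and give $X$ the K\"ahler metric $\omega'=\theta+t\omega$. The eigenvalues of $\theta$ with respect to $\omega'$ are $\gamma_k=\lambda_k/(\lambda_k+t)$. With $e=1/(t-1)$, they satisfy
\[
-e\leq\gamma_k\leq1\quad\text{for all $k$,}\qquad\gamma_k\geq1-e\quad\text{for $k>q$.}
\]
Up to a positive factor, the eigenvalues of the curvature operator in the Bochner--Kodaira--Nakano identity on $L$-valued $(i,j)$-forms are
\[
\sum_{k\in I}\gamma_k+\sum_{k\in J}\gamma_k-\sum_{k=1}^n\gamma_k=\sum_{k\in I\cap J}\gamma_k-\sum_{k\notin I\cup J}\gamma_k,\qquad|I|=i,\quad|J|=j.
\]
The right-hand side is at least
\[
(|I\cap J|-q-ne)-(n-|I\cup J|)=i+j-n-q-ne.
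\]
This is positive for $i+j>n+q$, because $ne<1$. Hence there are no non-zero harmonic $L$-valued $(i,j)$-forms.
\end{proof}

\begin{remark}
Let $\mathcal G$ be a nef vector bundle of rank $s$ on a projective manifold $X$ of dimension $n$, and suppose that $\cO_{\PP(\mathcal G)}(1)$ is $q$-ample. We can apply Corollary~\ref{cor: vanishing} on $\PP(\mathcal G)$ and use Le Potier's isomorphism
\[
H^j(X,\Omega^i_X\otimes\mathcal G)\simeq H^j\big(\PP(\mathcal G),\Omega^i_{\PP(\mathcal G)}(1)\big).
\]
It follows that $H^j(X,\Omega_X^i\otimes\mathcal G)=0$ for $i+j\geq n+s+q$. When $\cO_{\PP(\mathcal G)}(1)$ is semi-ample, this is due to Sommese~\cite{Sommese}.
\end{remark}

\subsection{The Lefschetz theorem and finite morphisms}

Once $L$ is known to be $q$-positive, the Lefschetz theorem follows from Bott's Morse-theoretic argument~\cite{Bott}, as in~\cite[\S10]{Ottem}.

\begin{proof}[Proof of Corollary~\ref{cor: lefschetz}]
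By Theorem~\ref{thm: kahler}, there is a metric on $L$ whose curvature form $\theta$ has at least $n-q$ positive eigenvalues everywhere. Let $s$ be the section defining $D$. Then, $\varphi=-\log|s|$ is an exhaustion function of $X\setminus D$ with $\ddc\varphi=\theta$. By definition, this means that $X\setminus D$ is $(q+1)$-complete.

After a small perturbation, we may assume that $\varphi$ is a Morse function whose Levi form still has at least $n-q$ positive eigenvalues. Let $W$ be a real subspace on which the Hessian of $\varphi$ at a critical point is negative definite. The Levi form is negative definite on $W\cap\sqrt{-1}\,W$, which has complex dimension at least $\dim_{\RR}W-n$. Thus every critical point has index at most $n+q$.

Applying Morse theory to $-\varphi$, we see that for each regular value $c$ the manifold $X$ is obtained, up to homotopy, from $D\cup\{\varphi\geq c\}$ by attaching cells of dimension at least $n-q$. These sets form a basis of neighborhoods of $D$, and $D$ is a deformation retract of one of its neighborhoods. It follows that $(X,D)$ is $(n-q-1)$-connected.
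\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: finite}]
Let $\omega$ be a K\"ahler form on $X$. The class $f^*[\omega]$ is nef and has positive volume on every irreducible analytic subset, so it is K\"ahler by the case $q=0$ of Theorem~\ref{thm: kahler}. If $V'\subset X'$ is irreducible of dimension $d>q$, then $V=f(V')$ has dimension $d$, and
\[
\int_{V'}(f^*\alpha)^{d-q}\wedge(f^*\omega)^q=\deg(V'/V)\int_V\alpha^{d-q}\wedge\omega^q.
\]
Every irreducible $V\subset X$ of dimension $d$ arises in this way. Hence Theorem~\ref{thm: kahler}\eqref{k: numerical} holds for $\alpha$ if and only if it holds for $f^*\alpha$.
\end{proof}

\begin{thebibliography}{DPS96}

\bibitem[AG62]{AG}
A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962), 193--259.

\bibitem[BK07]{BK}
Z.~B{\l}ocki and S.~Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2089--2093.

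\bibitem[Bot59]{Bott}
R.~Bott, \emph{On a theorem of Lefschetz}, Michigan Math. J. \textbf{6} (1959), 211--216.

\bibitem[Bro12]{Brown}
M.~V. Brown, \emph{Big $q$-ample line bundles}, Compos. Math. \textbf{148} (2012), 790--798.

\bibitem[Che21]{Chen}
G.~Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. \textbf{225} (2021), 529--602.

\bibitem[Chi16]{Chiose}
I.~Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. \textbf{26} (2016), 603--615.

\bibitem[DaP21]{DatarPingali}
V.~V. Datar and V.~P. Pingali, \emph{A numerical criterion for generalised Monge--Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. \textbf{31} (2021), 767--814.

\bibitem[Dem11]{Demailly-converse}
J.-P. Demailly, \emph{A converse to the Andreotti--Grauert theorem}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{20} (2011), 123--135.

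\bibitem[Dem12]{Demailly-book}
J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DP04]{DP}
J.-P. Demailly and M.~P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. (2) \textbf{159} (2004), 1247--1274.

\bibitem[DPS94]{DPS94}
J.-P. Demailly, T.~Peternell, and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[DPS96]{DPS96}
J.-P. Demailly, T.~Peternell, and M.~Schneider, \emph{Holomorphic line bundles with partially vanishing cohomology}, Proceedings of the Hirzebruch 65 Conference on Algebraic Geometry, Israel Math. Conf. Proc., vol.~9, 1996, 165--198.

\bibitem[FM24]{FangMa}
H.~Fang and B.~Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, Adv. Math. \textbf{454} (2024).

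\bibitem[Gir76]{Girbau}
J.~Girbau, \emph{Sur le th\'eor\`eme de Le Potier d'annulation de la cohomologie}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 355--358.

\bibitem[GK15]{GK}
D.~Greb and A.~K\"uronya, \emph{Partial positivity: geometry and cohomology of $q$-ample line bundles}, Recent advances in algebraic geometry, London Math. Soc. Lecture Note Ser., vol.~417, 2015, 207--239.

\bibitem[K\"ur13]{Kuronya}
A.~K\"uronya, \emph{Positivity on subvarieties and vanishing of higher cohomology}, Ann. Inst. Fourier \textbf{63} (2013), 1717--1737.

\bibitem[Lam99]{Lamari}
A.~Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999), 263--285.

\bibitem[Laz04]{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LS15]{LS}
M.~Lejmi and G.~Sz\'ekelyhidi, \emph{The J-flow and stability}, Adv. Math. \textbf{274} (2015), 404--431.

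\bibitem[Mat13]{Matsumura}
S.~Matsumura, \emph{Asymptotic cohomology vanishing and a converse to the Andreotti--Grauert theorem on surfaces}, Ann. Inst. Fourier \textbf{63} (2013), 2199--2221.

\bibitem[Ott12]{Ottem}
J.~C. Ottem, \emph{Ample subvarieties and $q$-ample divisors}, Adv. Math. \textbf{229} (2012), 2868--2887.

\bibitem[Pop16]{Popovici}
D.~Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016), 649--655.

\bibitem[Siu74]{Siu}
Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

\bibitem[Som78]{Sommese}
A.~J. Sommese, \emph{Submanifolds of abelian varieties}, Math. Ann. \textbf{233} (1978), 229--256.

\bibitem[Tot13]{Totaro}
B.~Totaro, \emph{Line bundles with partially vanishing cohomology}, J. Eur. Math. Soc. \textbf{15} (2013), 731--754.

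\bibitem[Xia15]{Xiao}
J.~Xiao, \emph{Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds}, Ann. Inst. Fourier \textbf{65} (2015), 1367--1379.

\bibitem[Yan19]{Yang}
X.~Yang, \emph{A partial converse to the Andreotti--Grauert theorem}, Compos. Math. \textbf{155} (2019), 89--99.

\bibitem[Yau78]{Yau}
S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
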